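\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{question*}{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\wC}{\widehat{\mathbb{C}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
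\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\CV}{CV}
\DeclareMathOperator{\Jac}{Jac}

\title[Polynomial models near postcritical sets]{Rational Maps are Polynomial near Non-Separating Postcritical Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a straightening theorem that requires no polynomial-like restriction. If the postcritical set of a rational map is infinite, has connected complement and does not contain the Julia set, then on the orbits that stay near this set the map is hybrid conjugate to a polynomial. As an application, we extend the local connectivity theorems of Yoccoz and of Kozlovski and van Strien to rational maps for which no puzzle is known. If the postcritical set is totally disconnected, there is no indifferent cycle, and the map is not infinitely renormalizable in a topological sense, then pullbacks of small disks shrink, and the Julia set is locally connected whenever it is connected. We also identify the postcritical sets of quadratic rational maps with two irrationally indifferent fixed points, for all rotation numbers.
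\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\colon\wC\to\wC$ be a rational map of degree $d\ge2$. We write $J$ for its Julia set and $P$ for its \emph{postcritical set}, the closure of the union of the forward orbits of its critical values. Away from $P$ the map expands a hyperbolic metric, so the difficult part of its dynamics is carried by the orbits that stay near $P$. For a compact set $W$ we put
\[
K_W:=\{z: f^n(z)\in W\text{ for all }n\ge0\}.
\]
A \emph{hybrid conjugacy on $K$} from $f$ to $g$, where $K$ is compact and forward invariant, is a quasiconformal homeomorphism $h$ of $\wC$ such that $h\circ f=g\circ h$ on $K$ and $\bar\partial h=0$ almost everywhere on $K$.

Dudko and Luo describe these orbits on the closure of a Sierpinski carpet hyperbolic component of disjoint type. There, every non-repelling cycle has a quadratic-like restriction, which the Douady--Hubbard theorem turns into a quadratic polynomial \cite[Theorem B]{DLuo}. Beyond carpets such restrictions need not exist, and they propose sector renormalization as a substitute for straightening. The rigidity theory of rational maps meets the same difficulty. Its main tools were built for polynomials, and a general rational map has no known piece to which they apply.

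\begin{question*}
Is the dynamics of a rational map near its postcritical set that of a polynomial?
\end{question*}

We will answer this question under a topological hypothesis alone.

\begin{defn}\label{dfn:nonsep}
We say that $f$ is \emph{non-separating} if $P$ is infinite and some component $X$ of $\wC\setminus P$ meets $J$ and satisfies $f^{-1}(X)\subset X$. We call $L:=\wC\setminus X$ the \emph{postcritical hull}.
\end{defn}

The condition holds whenever $P$ is infinite, $\wC\setminus P$ is connected and $J\not\subset P$. It also allows $P$ to enclose Siegel disks. It puts no restriction on the number or recurrence of the critical points, or on rotation numbers.

\begin{maintheorem}[Polynomial models]\label{thm:A}
Let $f$ be a non-separating rational map. Then there are a compact neighborhood $W$ of its postcritical hull, a polynomial $p$, and a hybrid conjugacy on $K_W$ from $f$ to $p$. If $f$ has no indifferent cycle, then $p$ can be chosen to have none.
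\end{maintheorem}

Theorem~\ref{thm:A} makes the puzzles of $p$ available for the study of $f$. We say that \emph{pullbacks of $f$ shrink} if, for some $r>0$, the diameters of the components of $f^{-n}(B(z,r))$ tend to $0$ as $n\to\infty$, uniformly in $z\in J$.

\begin{defn}\label{dfn:sol}
We say that $f$ is \emph{solenoidal} if there are compact sets $P\cap J\supset Z_1\supset Z_2\supset\cdots$ and integers $s_n\to\infty$ such that
\begin{itemize}
\item $f^{s_n}(Z_n)=Z_n$, and $f^{s_n}$ is not uniformly expanding on $Z_n$;
\item $Z_n$ is infinite, and any two of $Z_n,f(Z_n),\dots,f^{s_n-1}(Z_n)$ have finite intersection.
\end{itemize}
\end{defn}

This is a topological form of infinite renormalizability. For an infinitely renormalizable quadratic polynomial, the $Z_n$ are the small postcritical sets.

\begin{maintheorem}[Local connectivity]\label{thm:B}
Let $f$ be a rational map without indifferent cycles. Assume that $P$ is totally disconnected, or that $f$ is non-separating. If $f$ is not solenoidal, then pullbacks of $f$ shrink. If in addition $J$ is connected, then it is locally connected.
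\end{maintheorem}

\begin{rmk}
Some hypothesis on the position of $P$ is needed. Suppose that $z\mapsto e^{it}z^2(z-3)/(1-3z)$ has irrational rotation number on the unit circle. This map has no indifferent cycle and is not solenoidal, but the pullbacks of an arc of the circle do not shrink. Our method says nothing about maps such as those with $P=\wC$.

If $P\cap J$ is minimal, then a solenoidal map factors on it onto an adding machine. So Theorem~\ref{thm:B} covers, for instance, Fibonacci recurrence with any critical order. Our hypothesis is somewhat stronger than finite renormalizability, because a non-renormalizable map can have an adding machine as its postcritical set \cite{BKM}. We do not know whether the two can be interchanged in Theorem~\ref{thm:B}.
\end{rmk}

After reviewing earlier work in \S\ref{ss:hist}, we state in \S\ref{ss:key} the stability theorem on which both results rest. In \S\ref{ss:z2} we apply it to the boundary of the hyperbolic component of $z^2$, and in \S\ref{ss:outline} we outline its proof.

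\subsection{Historical background}\label{ss:hist}
Douady and Hubbard proved that a polynomial-like map is hybrid equivalent to a polynomial \cite{DH85}. Their surgery uses a fundamental annulus that each orbit crosses at most once. Lyubich showed that hybrid classes of quadratic-like germs are complex submanifolds \cite{Lyu}. For related results see \cite{ALM} and, for generalized polynomial-like maps, the recent work of Lin, Shen and Wang \cite{LSW}. These theorems start from a domain whose preimages are nested in it. We assume no such domain, and orbits may enter and leave a neighborhood of $P$ infinitely often.

Yoccoz proved local connectivity for finitely renormalizable quadratic polynomials without indifferent cycles \cite{Hub}. Kahn and Lyubich treated unicritical polynomials \cite{KL}, and Kozlovski and van Strien treated all degrees \cite{KvS}. For rational maps, results of this kind have been obtained along two lines. One assumes finiteness or expansion along critical orbits \cite{TY,Mih}. The other builds a puzzle from the Fatou components of a special family, such as Newton maps \cite{Roe,DS} or simple parabolic maps \cite{GGP}. The survey \cite{CDKS} explains how much follows once a puzzle is available. Theorem~\ref{thm:B} needs neither expansion nor Fatou components.

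Our analytic tool is the pushforward of quadratic differentials. Its strict contraction underlies Thurston's theorem \cite{DH93} and McMullen's work on skinning maps \cite{McM}. It was applied to infinite postcritical sets by Epstein \cite{Eps}, Levin \cite{Lev}, Makienko \cite{Mak} and Avila \cite{Avi}, typically near non-repelling cycles or under summability conditions. Iterated lifting of holomorphic motions was used by Levin, Shen and van Strien \cite{LSS}. The new ingredient here is a summability estimate that holds for every non-separating map and survives non-autonomous quasiregular perturbation (Theorem~\ref{thm:sum}).

\subsection{Hybrid stability}\label{ss:key}
Let $f$ be non-separating, and normalize it so that $\infty\in X$. As $f(L)\subset L$, there are no poles on $L$. We call an open set $N\supset L$ a \emph{standard neighborhood} if $\overline N$ is a finite union of disjoint closed disks in $\C$ with real-analytic boundaries, and $f$ has no pole in $\overline N$ and no critical point on $\partial N$. Since $X$ is connected, $L$ has arbitrarily small standard neighborhoods. Let $\cA(N)$ be the Banach space of functions that are holomorphic in $N$ and $C^2$ on $\overline N$.

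\begin{maintheorem}[Hybrid stability]\label{thm:C}
Let $f$ be non-separating and let $N$ be a standard neighborhood. There are a compact neighborhood $W\subset N$ of $L$ and a complex submanifold $\cL\subset\cA(N)$ of finite codimension through $f$ with the following property. For every $g\in\cL$ there is a hybrid conjugacy $h_g$ on $K_W$ from $f$ to $g$, and $h_g|K_W$ is a holomorphic motion over $\cL$.
\end{maintheorem}

Polynomials are dense in $\cA(N)$, and a submanifold of finite codimension meets every dense linear subspace. This is how Theorem~\ref{thm:C} gives Theorem~\ref{thm:A}.

\subsection{The example of $\mathcal H_{z^2}$}\label{ss:z2}
Quadratic rational maps with two irrationally indifferent fixed points lie on the boundary of the hyperbolic component $\mathcal H_{z^2}$ of $z^2$. For rotation numbers of bounded type, Yampolsky and Zakeri showed that they are matings of Siegel polynomials \cite{YZ}. Using pseudo-Siegel bounds \cite{DL}, Dudko and Luo proved for all rotation numbers that the two postcritical sets are separated by an annulus \cite[Theorem D]{DLuo}. Taking this separation as our only input from renormalization theory, we identify the two sets.

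\begin{maintheorem}[Bi-neutral quadratics]\label{thm:D}
Let $f$ be a quadratic rational map with two irrationally indifferent fixed points $\alpha_1,\alpha_2$ of multipliers $\rho_1,\rho_2$. The orbit closures $P_1,P_2$ of its critical values can be labeled so that, for $j=1,2$, there is a hybrid conjugacy on $P_j\cup\{\alpha_j\}$ from $f$ to $z\mapsto\rho_jz+z^2$. It sends $\alpha_j$ to $0$ and $P_j$ onto the postcritical set of this polynomial.
\end{maintheorem}

Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} do not depend on \cite{DLuo} or \cite{DL}.

\subsection{Outline of the proof of Theorem \ref{thm:C}}\label{ss:outline}
Given a small $w\in\cA(N)$, we look for a rational map $R$ near $f$ such that $R\circ(\id+w)$ is conjugate to $f$ on $K_W$.

\subsection*{Step 1: differentials spend bounded time far from $P$}
We extend $\id+w$ to a diffeomorphism that is holomorphic off a compact set $A\subset X$, and run a version of Thurston's iteration. The derivative of its $n$th step with respect to $w$ is bounded by $\sum_{k<n}\sup_A|u_k|$, where the $u_k$ are successive pushforwards of one quadratic differential. Mass that lies on $A$ partly cancels within a bounded time, unless much more mass lies on a slightly larger set $A'$. A count of visits shows that the total mass on $A'$, summed over time, is comparable to the sum above. Hence the sum is bounded.

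\subsection*{Step 2: a slowly varying iteration}
The bound remains valid if a different $w$ is used at each step. We turn the perturbation on in $n$ equal increments. The last two iterates then differ by $O(1/n)$, and any limit is a conjugacy.

\subsection*{Structure of the paper}
The perturbations are set up in \S\ref{sec:pert}, and Step 1 is carried out in \S\ref{sec:sum}. Theorems~\ref{thm:C} and~\ref{thm:A} are proved in \S\ref{sec:stab} and \S\ref{sec:poly}. In \S\ref{sec:puzzle} we locate the continua that a polynomial fails to expand, and in \S\ref{sec:lc} we deduce Theorem~\ref{thm:B}. Theorem~\ref{thm:D} is proved in \S\ref{sec:bineutral}.

\subsection*{Notations}
A compact set is \emph{full} if its complement is connected. We write $U_\delta(S)$ for the $\delta$-neighborhood of $S$, and $\sigma_K$ for the hyperbolic metric of $\wC\setminus K$. A quadratic differential $u(z)\,dz^2$ is identified with its coefficient, $|u|$ also denotes the associated area measure, and $\|u\|:=\int|u|$. In \S\S\ref{sec:pert}--\ref{sec:stab}, the letter $C$ denotes constants that depend only on $f$, $N$ and the choices made in \S\ref{ss:choices}.

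\section{Admissible perturbations}\label{sec:pert}

Until the end of \S\ref{sec:poly}, we fix a non-separating map $f$ with $\infty\in X$ and a standard neighborhood $N$, and write $\cA=\cA(N)$.

\subsection{The far region}\label{ss:choices}
Fix a bounded complex-linear operator $w\mapsto\hat w$ that extends $w\in\cA$ to a $C^2$ function supported in a fixed compact subset of $\C$. For small $\|w\|$,
\[
\Phi_w:=\id+\hat w
\]
is a diffeomorphism of $\wC$. It is holomorphic off a compact set $A_0\subset X\cap\C$ independent of $w$. We enlarge $A_0$ so that it contains a closed round disk $B$ centered at a point of $J$. Next we choose compact sets $A,A'\subset X\cap\C$ with
\[
A_0\subset\Int A,\qquad A\subset\Int A',\qquad \Int A'\text{ connected}.
\]
Finally we fix four distinct non-critical points $x_1,x_2,x_3,x_4\in P$.

\begin{defn}
A \emph{$\delta$-set} is a full compact set $K\ni x_1,x_2,x_3$ with $K\subset U_\delta(L)$ and $P\subset U_\delta(K)$. A \emph{$\delta$-step} from a $\delta$-set $K$ to a $\delta$-set $K'$ is a map $G=R\circ\Phi_w$ such that
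\begin{itemize}
\item $\|w\|<\delta$, and $R$ is rational and $\delta$-close to $f$ in the spherical metric;
\item $K'$ contains $G(K)$ and the critical values of $R$.
\end{itemize}
A \emph{$\delta$-chain} is a sequence of $\delta$-steps $G_k=R_k\circ\Phi_{w_k}$ from $K_k$ to $K_{k+1}$, $k\ge0$. We write $G_{j,k}:=G_{k-1}\circ\dots\circ G_j$.
\end{defn}

We always take $\delta$ so small that $U_\delta(L)$ is compactly contained in $N\setminus A'$. Since $\partial X\subset P$, the complements of $\delta$-sets converge to $X$ in the Carath\'eodory sense as $\delta\to0$. Hence their hyperbolic metrics converge to $\sigma_L$ locally uniformly in $X$.

\subsection{Expansion}

\begin{lem}\label{lem:exp}
There is $\lambda>1$ such that the following holds for small $\delta$. If $G$ is a $\delta$-step from $K$ to $K'$ and $G(z)\notin K'$, then $DG(z)$ strictly expands every nonzero vector from $\sigma_K$ to $\sigma_{K'}$. If $z\in A$, it expands by a factor of at least $\lambda$.
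\end{lem}

\begin{proof}
First, $X$ contains a point $y_*$ of $f^{-1}(P)$. Otherwise the boundary of the open set $f^{-1}(X)\subset X$, which lies in $f^{-1}(P)$, would miss $X$. Then $f^{-1}(X)=X$, and Montel's theorem would place $X$ in the Fatou set.

Write $G=R\circ\Phi$ and $Y=\wC\setminus R^{-1}(K')$, and let $\sigma^Y$ be the hyperbolic metric of $Y$. The covering $R\colon Y\to\wC\setminus K'$ is a local isometry, so it suffices to study $\Phi$. The set $Y$ misses $\Phi(K)$ and a point $y$ that tends to $y_*$ as $\delta\to0$. The domain $\wC\setminus(\Phi(K)\cup\{y\})$ converges to $X\setminus\{y_*\}$, whose hyperbolic metric exceeds $\sigma_L$ by a definite factor on $A'$. Also $\Phi\to\id$ in $C^1$. So there is $\lambda>1$ such that, for small $\delta$, the map $\Phi$ expands from $\sigma_K$ to $\sigma^Y$ by at least $\lambda$ on $A\cap\Phi^{-1}(Y)$.

Define a conformal metric $\tau$ on $Y$ by
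\[
\tau=\lambda^{-1}\sigma^Y\ \text{ on }\Phi(A),\qquad
\tau=\max(\lambda^{-1}\sigma^Y,\Phi_*\sigma_K)\ \text{ off }\Phi(A_0).
\]
The two formulas agree where both apply, so $\tau$ is ultrahyperbolic. By the Ahlfors--Schwarz lemma in its strong form \cite{Hei}, on each component of $Y$ either $\tau<\sigma^Y$ everywhere or $\tau\equiv\sigma^Y$. Equality is impossible on a component that meets $\Phi(A)$. Any other component is mapped by $\Phi^{-1}$ conformally onto a proper subdomain of $\wC\setminus K$, and the Schwarz--Pick lemma gives the strict inequality.
\end{proof}

\subsection{Transport of differentials}
Let $\cQ(K)$ be the space of meromorphic quadratic differentials on $\wC$ whose poles are simple and lie in $K$. For $u\in\cQ(K)$ and a vector field $v$ on $K$, set
\[
m(u):=\sup_A|u|,\qquad \langle u,v\rangle:=\sum_{a\in K}\Res_a(u)\,v(a).
\]
If $v$ is a $C^1$ vector field on the sphere, then Stokes' formula gives
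\begin{equation}\label{eq:stokes}
\langle u,v\rangle=-\frac1\pi\int u\,\bar\partial v.
\end{equation}
We will use the differentials and the density
\[
q_y(z):=\frac1{z-y}\prod_{i=1}^3\frac{y-x_i}{z-x_i},\qquad
\omega(z):=\frac1{1+|z|}\prod_{i=1}^3\frac1{|z-x_i|}.
\]
For $y\in N$ we have $\|q_y\|\le C$. For $y$ near $x_4$ we have $\omega\le C|q_y|$.

For $\Phi=\Phi_w$ and an integrable measurable differential $u$, define
\[
(\Phi_*u)(\Phi(z)):=u(z)\,\frac{\overline{\partial\Phi(z)}}{\partial\Phi(z)\,\Jac\Phi(z)}.
\]
This is the usual pushforward wherever $\Phi$ is holomorphic, and $|\Phi_*u|$ is the pushforward of the measure $|u|$. For $G=R\circ\Phi$ put $G_*:=R_*\Phi_*$. Then $|G_*u|\le G_*|u|$.

\begin{lem}\label{lem:transport}
Let $K$ be a $\delta$-set, $\|w\|<\delta$, $\Phi=\Phi_w$ and $u\in\cQ(K)$. There is $\tilde u\in\cQ(\Phi(K))$ such that
\begin{enumerate}
\item $\Res_{\Phi(a)}\tilde u=\Res_a(u)/\Phi'(a)$ for $a\in K\setminus\{x_1,x_2,x_3\}$;
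\item $\tilde u=\Phi_*(u+e)$, where $|e|\le C\|w\|\,m(u)\,\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
The differential $\Phi_*u$ is meromorphic off $\Phi(A_0)$ and has the residues in (1). Let $\theta$ be its $\bar\partial$-derivative away from the poles. It is supported on $\Phi(A_0)$, and the Cauchy estimates for $u$ on $A_0$ give $|\theta|\le C\|w\|m(u)$. Let $\tilde q_\zeta$ be defined as $q_\zeta$, with $\Phi(x_i)$ in place of $x_i$, and set
\[
\tilde u:=\Phi_*u-\frac1\pi\int\theta(\zeta)\,\tilde q_\zeta\,|d\zeta|^2 .
\]
The correction cancels $\theta$, and its only poles are simple poles at the $\Phi(x_i)$. It satisfies (2) because $\int_{\Phi(A_0)}|z-\zeta|^{-1}|d\zeta|^2\le C/(1+|z|)$.
\end{proof}

Given a $\delta$-chain and $u_0\in\cQ(K_0)$, we define
\begin{equation}\label{eq:rec}
u_{k+1}:=(R_k)_*\tilde u_k=(G_k)_*(u_k+e_k)\in\cQ(K_{k+1}),\qquad m_k:=m(u_k),
\end{equation}
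where $\tilde u_k$ and $e_k$ come from Lemma~\ref{lem:transport} with $w=w_k$.

\section{\emph{A priori} bounds for pushforwards}\label{sec:sum}

In this section, we prove the main estimate.

\begin{theorem}\label{thm:sum}
There are $\delta_0>0$ and $C_0$ with the following property. Consider a $\delta_0$-chain with $w_k=0$ for $k\ge n$, and let $u_0=q_y$ with $y\in K_0$. Then
\[
\sum_{k<n}m_k\le C_0 .
\]
\end{theorem}

\subsection{Counting visits}
Fix a $\delta$-chain. We say that a point $z$ is \emph{free from $j$ to $k$} if $G_{j,i}(z)\notin A$ for $j<i<k$. Let $\mathcal N_j(z)$ be the number of $k>j$ such that $z$ is free from $j$ to $k$ and $G_{j,k}(z)\in A'$.

\begin{lem}\label{lem:visits}
For small $\delta$, every $j$ and every $y\in K_j$, we have $\int\mathcal N_j\,|q_y|\le C$.
\end{lem}

\begin{proof}
Cover $A'$ by finitely many closed round disks in $X$. Let $D$ be one of them, and choose a smooth Jordan domain $\Omega\Subset X$ that contains $D\cup B$. For small $\delta$, the set $\overline\Omega$ misses every $K_k$, and any two points of $\Omega$ are joined in $\Omega$ by a path of $\sigma_{K_k}$-length at most $C$.

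The critical values of $G_{j,k}$ lie in $K_k$. So its inverse branches $g\colon\Omega\to\wC\setminus K_j$ are diffeomorphisms onto disjoint images. Call $g$ \emph{free} if $g(\zeta)$ is free from $j$ to $k$ for some $\zeta\in\Omega$. Then $\mathcal N_j$ is at most the sum of the indicator functions of $g(D)$, over all $D$, all $k>j$ and all free $g$.

\smallskip\noindent\emph{Claim.} There is $M$, independent of $\delta$, such that for every free $g$ and every $\zeta'\in\Omega$, we have $G_{j,i}(g(\zeta'))\in A_0$ for at most $M$ indices $j<i<k$.

\smallskip
Join $\zeta$ to $\zeta'$ in $\Omega$ by a path $\gamma$ of length at most $C$. Let $l_i$ be the $\sigma_{K_i}$-length of $\gamma_i:=G_{j,i}(g(\gamma))$. By Lemma~\ref{lem:exp}, $l_i\le l_{i+1}$. For $j<i<k$, the path $\gamma_i$ starts outside $A$. If it ends in $A_0$, it has a subarc in $A$ of length at least a fixed $r>0$, and then $l_{i+1}\ge l_i+(\lambda-1)r$. Since $l_k\le C$, the claim follows.

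The claim has two consequences. First, a free branch has dilatation at most $(1+C\delta)^{M+1}\le2$. Second, a point $z$ lies in $g(B)$ for at most $M+1$ free branches $g$. Indeed, such branches have distinct final times $k_1<\dots<k_s$, and the orbit of $z$ is in $B\subset A_0$ at the times $k_1,\dots,k_{s-1}$. The claim for the last branch gives $s-1\le M$.

It remains to show that for every free $g$,
\begin{equation}\label{eq:harn}
\int_{g(D)}|q_y|\le C\int_{g(B)}|q_y|.
\end{equation}
Write $g=\varphi\circ\psi$, where $\psi\colon\Omega\to\D$ is $2$-quasiconformal and sends the center of $B$ to $0$, and $\varphi$ is univalent. By compactness, $\psi(D\cup B)$ lies in a fixed compact subset of $\D$, and $\psi(B)$ contains a fixed disk. We may assume $y\ne x_i$, since otherwise $q_y=0$. The map $\varphi$ omits $y,x_1,x_2,x_3$. So $\varphi^*q_y$ is a constant times the product of the derivatives of the two univalent functions
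\[
\log\frac{\varphi-y}{\varphi-x_1}\qquad\text{and}\qquad\log\frac{\varphi-x_2}{\varphi-x_3}.
\]
The Koebe distortion theorem now gives \eqref{eq:harn}. Summing \eqref{eq:harn} over the free branches, we obtain at most $C(M+1)\|q_y\|$.
\end{proof}

\begin{lem}\label{lem:harnack}
There is $C_1$ such that, for small $\delta$ and $u_0=q_y$ with $y\in K_0$,
\[
\sum_{k<n}\int_{A'}|u_k|\le C_1\Big(1+\sum_{k<n}m_k\Big).
\]
\end{lem}

\begin{proof}
Choose $y_j\in K_j$ within $\delta$ of $x_4$. Put $\nu_j:=|u_j|\mathbf 1_A+|e_j|$ for $j\ge1$, and $\nu_0:=|u_0|+|e_0|$. By Lemma~\ref{lem:transport},
\[
\nu_j\le Cm_j|q_{y_j}|\quad(j\ge1),\qquad \nu_0\le|q_y|+Cm_0|q_{y_0}|.
\]
By \eqref{eq:rec}, we have $|u_1|\le(G_0)_*\nu_0$, and $|u_{k+1}|\le(G_k)_*(|u_k|\mathbf 1_{\wC\setminus A}+\nu_k)$ for $k\ge1$. Induction on $k\ge1$ gives
\[
|u_k|\le\sum_{j<k}(G_{j,k})_*\big(\nu_j\,\mathbf 1_{\{\text{free from }j\text{ to }k\}}\big).
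\]
Hence $\sum_{1\le k<n}\int_{A'}|u_k|\le\sum_{j<n}\int\mathcal N_j\,\nu_j$, and Lemma~\ref{lem:visits} applies.
\end{proof}

\subsection{Cancellation}
The next lemma is a uniform version of the strict contraction in \cite{DH93}.

\begin{lem}\label{lem:cancel}
For every $\eta>0$ there are $\ell\ge1$ and $\kappa>0$ such that the following holds for small $\delta$. For every $\delta$-chain and every $u\in\cQ(K_k)$ with $m(u)\ge\eta\int_{A'}|u|$,
\[
\|(G_{k+\ell-1})_*\cdots(G_k)_*u\|\le\|u\|-\kappa\,m(u).
\]
\end{lem}

\begin{proof}
We may assume that $m(u)=1$. Then $u$ belongs to the compact family $\mathcal F$ of holomorphic functions on $\Int A'$ with $m(u)=1$ and $L^1$-norm at most $1/\eta$. For $u\in\mathcal F$ put
\[
\kappa_\ell(u):=\|u\mathbf 1_B\|-\|(f^\ell)_*(u\mathbf 1_B)\|\ge0 .
\]
This is continuous in $u$ and non-decreasing in $\ell$. We show that for each $u$ it is eventually positive.

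Let $c$ be a critical point with infinite orbit, and fix $s$ with $d^s>2d-2$. Choose $j\ge1$ so that $b=f^j(c)$ is not a critical value of $f^s$. As $b$ is not periodic, a forward orbit contains at most one of the $d^s$ points of $f^{-s}(b)$. So some $a\in f^{-s}(b)$ is not a critical value of any iterate.

Since $\Int A'$ is connected, $u$ has no zero on some disk $B'\subset B$ that meets $J$. The points $a$ and $c$ are not exceptional, so they lie in $f^i(B')$ for all large $i$. Hence, for large $\ell$, there are $z_1,z_2\in B'\cap f^{-\ell}(b)$ at which $f^\ell$ has local degree $1$ and at least $2$, respectively. Take inverse branches $g_1,g_2$ of $f^\ell$ near $z_1,z_2$, defined on a slit neighborhood of $b$. If $\kappa_\ell(u)=0$, then the holomorphic function $g_2^*u/g_1^*u$ is positive, hence constant. But it tends to infinity at $b$. So $\kappa_\ell(u)>0$.

By compactness there are $\ell$ and $\kappa$ with $\kappa_\ell\ge2\kappa$ on $\mathcal F$. As $\delta\to0$, the contractions $G_*$ converge to $f_*$ strongly on $L^1$. The convergence is uniform on compact sets, and $\{u\mathbf 1_B:u\in\mathcal F\}$ is compact in $L^1$. So for small $\delta$ the part $u\mathbf 1_B$ loses at least $\kappa$ in norm after $\ell$ steps. The norm of the remaining part does not increase.
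\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Apply Lemma~\ref{lem:cancel} with $\eta=1/(3C_1)$. Put $S=\sum_{k<n}m_k$. Since $e_k=0$ for $k\ge n$, we have $\sum_k\|e_k\|\le C\delta S$. For every $k$,
\[
\kappa m_k\le\kappa\eta\int_{A'}|u_k|+\Big(\|u_k\|-\|u_{k+\ell}\|+\sum_{i=k}^{k+\ell-1}\|e_i\|\Big).
\]
Indeed, the bracket is always non-negative by \eqref{eq:rec}, and it is at least $\kappa m_k$ if $m_k\ge\eta\int_{A'}|u_k|$. We sum over $k<n$. The norms telescope, and each $\|u_k\|$ is at most $C+C\delta S$. With Lemma~\ref{lem:harnack} we get
\[
\kappa S\le\tfrac13\kappa(1+S)+C\ell+2C\ell\delta S.
\]
Choose $\delta_0$ so small that all the lemmas above apply and $2C\ell\delta_0\le\kappa/3$. Then $S\le1+3C\ell/\kappa$.
\end{proof}

\section{Hybrid stability}\label{sec:stab}

Let $W\subset U_{\delta_0/2}(L)$ be the closure of a standard neighborhood, and put $K:=K_W\supset L$. The set $K$ is full. Indeed, let $U$ be a bounded component of $\C\setminus K$. The set $W$ is full and contains no pole, and $f^n(\partial U)\subset W$ for all $n$. By induction and the maximum principle, $f^n(U)\subset W$ for all $n$, which is absurd.

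Let $\CV$ be the set of critical values of $f$. We will prove the following more precise form of Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:stab}
On some ball $\B=\{\|w\|<\eps\}\subset\cA$ there are a holomorphic family of rational maps $R_w$ and a holomorphic motion $h_w$ of $K$, with $R_0=f$ and $h_0=\id$, such that
\begin{enumerate}
\item $h_w$ extends to a hybrid conjugacy on $K$ from $f$ to $R_w\circ(\id+w)$;
\item the critical values of $R_w$ are the points of $h_w(\CV)$, and $R_w\circ\Phi_w$ is a $\delta_0$-step from $h_w(K)$ to itself.
\end{enumerate}
\end{theorem}

\subsection{The iteration}
By the measurable Riemann mapping theorem, the critical values of $f$ can be moved independently. There is a holomorphic family $f_a$, indexed by the maps $a\colon\CV\to\C$ close to the inclusion, such that $f_a\circ\psi_a'=\psi_a\circ f$. Here $\psi_a,\psi'_a$ are holomorphic motions of the sphere and $\psi_a|\CV=a$.

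For $\bw=(w_0,\dots,w_{n-1})\in\B^n$, we construct holomorphic motions $h_n=\id$, $h_{n-1},\dots,h_0$ of $K$, based at $\bw=0$, and rational maps $R_k$ such that
\begin{equation}\label{eq:iter}
R_k\circ\Phi_k\circ h_k=h_{k+1}\circ f\ \text{ on }K,\qquad h_k(x_i)=x_i\quad(i=1,2,3),
\end{equation}
where $\Phi_k:=\Phi_{w_k}$.

Suppose that $h_{k+1}$ is defined and uniformly close to the identity. Put $R_k:=f_a\circ T$, where $a=h_{k+1}|\CV$ and $T$ is the M\"obius map near the identity for which $R_k(\Phi_k(x_i))=h_{k+1}(f(x_i))$. For $x\in K$, let $\tilde h_k(x)$ be the solution of
\[
R_k(\tilde h_k(x))=h_{k+1}(f(x))
\]
that is continuous in $\bw$ and equals $x$ at $\bw=0$. If $f(x)\notin\CV$, the right-hand side never meets a critical value of $R_k$, so the solution exists on all of $\B^n$. If $f(x)\in\CV$, it is $T^{-1}(\psi_a'(x))$. Distinct points never collide, so $\tilde h_k$ is a holomorphic motion. Set $h_k:=\Phi_k^{-1}\circ\tilde h_k$.

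A connected set of points close to a fiber of $f$ has small diameter. Therefore
\begin{equation}\label{eq:crude}
\dist(R_k,f)+\sup_K|h_k-\id|\le\beta\Big(\eps+\sup_{\B^n\times K}|h_{k+1}-\id|\Big),
\end{equation}
where $\beta$ is a fixed increasing function with $\beta(t)\to0$ as $t\to0$. As long as the right-hand side is small, $h_k(K)\subset N$, where $\Phi_k$ is holomorphic. So $h_k$ is a holomorphic motion. It depends only on $(w_k,\dots,w_{n-1})$.

\begin{lem}\label{lem:lip}
There are $C_2$ and $\eps>0$ such that the construction is possible for every $n$, and
\[
\sup_K\big|h_0^{\bw}-h_0^{\bw'}\big|\le C_2\max_k\|w_k-w_k'\|\qquad(\bw,\bw'\in\B^n).
\]
\end{lem}

\begin{proof}
The constant $C_2$ will be determined below, independently of $\eps$. We then choose $\eps$ so that $(C_2+1)\eps$ and $\beta((C_2+1)\eps)$ are less than $\delta_0/4$, and so small that the step above is defined.

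We argue by induction on $n$. The motions $h_1,\dots,h_n$ are within $C_2\eps$ of the identity, so $h_0$ is defined, and by \eqref{eq:crude} it is within $\delta_0/4$ of the identity. By S{\l}odkowski's theorem \cite{Slo}, each $h_k$ extends to a homeomorphism of the sphere, so $K_k:=h_k(K)$ is full. Thus the maps $G_k=R_k\circ\Phi_k$, continued by $G_k=f$ and $K_k=K$ for $k\ge n$, form a $\delta_0$-chain.

Differentiate in a direction $\dot\bw$. Let $v_k$ and $\tilde v_k$ be the velocities of $h_k$ and $\tilde h_k$, regarded as vector fields on $K_k$ and $\Phi_k(K_k)$. Then $v_n=0$ and $v_k(x_i)=0$ for $i=1,2,3$. Take $y\in K_0\setminus\{x_1,x_2,x_3\}$ and $u_0=q_y$, so that $\langle u_0,v_0\rangle=v_0(y)$, and define $u_k$ by \eqref{eq:rec}.

Put $\xi_k:=\dot\Phi_k\circ\Phi_k^{-1}$. Then $\tilde v_k=(\Phi_k)_*v_k+\xi_k$, and Lemma~\ref{lem:transport}(1) gives
\begin{equation}\label{eq:dual1}
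\langle\tilde u_k,\tilde v_k\rangle=\langle u_k,v_k\rangle+\langle\tilde u_k,\xi_k\rangle.
\end{equation}
We also have Thurston's duality (compare \cite{DH93}):
\begin{equation}\label{eq:dual2}
\langle\tilde u_k,\tilde v_k\rangle=\langle u_{k+1},v_{k+1}\rangle.
\end{equation}
To see it, let $S$ consist of the critical values of $R_k$ and the images of the poles of $\tilde u_k$. Choose a smooth vector field $\Xi$ equal to the constant $v_{k+1}(b)$ near each $b\in S$, and put
\[
\tilde\Xi:=(\Xi\circ R_k-\dot R_k)/R_k'.
\]
The critical points of $R_k$ move holomorphically with constant multiplicities, and the critical values move with velocity $\Xi$. Hence $\tilde\Xi$ is smooth. It equals $\tilde v_k$ at the poles of $\tilde u_k$, and $\bar\partial\tilde\Xi=R_k^*\bar\partial\Xi$. So \eqref{eq:dual2} follows from \eqref{eq:stokes}.

Adding \eqref{eq:dual1} and \eqref{eq:dual2} over $k$, we find
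\[
v_0(y)=-\sum_{k<n}\langle\tilde u_k,\xi_k\rangle.
\]
The field $\xi_k$ is holomorphic off $\Phi_k(A_0)$, and $|\bar\partial\xi_k|\le C\|\dot w_k\|$. By \eqref{eq:stokes} and Lemma~\ref{lem:transport}(2), the $k$th term is at most $C\|\dot w_k\|m_k$ in absolute value. Theorem~\ref{thm:sum} gives $|v_0(y)|\le CC_0\max_k\|\dot w_k\|$. We take $C_2=CC_0$ and integrate along segments.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
For $w\in\B$, run the iteration with
\[
\bw=\big(w,\tfrac{n-1}nw,\dots,\tfrac1nw\big),
\]
and denote the resulting $h_0,h_1,R_0$ by $h^n_w,\check h^n_w,R^n_w$. A step with zero perturbation preserves the identity. So $\check h^n_w$ is the motion $h_0$ for the sequence $(\frac{n-1}nw,\dots,\frac1nw,0)$, and Lemma~\ref{lem:lip} gives $|h^n_w-\check h^n_w|\le C_2\eps/n$.

The maps $h^n_w$ are uniformly Lipschitz in $w$. Apply S{\l}odkowski's theorem to $t\mapsto h^n_{tw}$. It extends $h^n_w$ to a homeomorphism of the sphere that fixes $x_1,x_2,x_3$ and has dilatation at most $(\eps+\|w\|)/(\eps-\|w\|)$. Since $\cA$ is separable, a subsequence of $(h^n_w|K,R^n_w)$ converges for all $w$. The limit $(h_w,R_w)$ is holomorphic in $w$, and each $h_w$ has a quasiconformal extension. Letting $n\to\infty$ in \eqref{eq:iter} gives the conjugacy and assertion (2).

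Finally, by \eqref{eq:iter}, near all but finitely many points of $K$ the map $h^n_w|K$ is the restriction of a holomorphic function. So its extension satisfies $\bar\partial h^n_w=0$ almost everywhere on $K$. This passes to the limit, because the derivatives converge weakly in $L^2_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The map $\Lambda(w):=R_w\circ(\id+w)$ is holomorphic from a neighborhood of $0$ in $\cA$ to $\cA$. Its derivative at $0$ is $w\mapsto f'w+\dot R(w)$, where $\dot R$ has finite rank. Since $f'$ does not vanish on $\partial N$, multiplication by $f'$ is injective with closed range of finite codimension. So the restriction of $\Lambda$ to $\ker\dot R$ embeds a small ball as a submanifold $\cL$ of finite codimension. For $g=\Lambda(w)\in\cL$ we take $h_g:=h_w$.
\end{proof}

\section{Polynomial models}\label{sec:poly}

In this section, we prove Theorem~\ref{thm:A}. Polynomials are dense in $\cA$, by dilation in each component of $N$ and Runge's theorem. So there are polynomials $r_1,\dots,r_m$ that span a complement of $T_f\cL$. By the implicit function theorem, on a ball $\cU\subset\cA$ around $f$ there is a holomorphic map
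\[
\pi\colon\cU\to\cL,\qquad \pi(g)=g+\sum_j a_j(g)\,r_j,
\]
that is the identity on $\cL\cap\cU$. It sends polynomials to polynomials. Hence $\cL\cap\cU$ contains a polynomial $p_0$, of some degree $d'\ge2$. This proves the first assertion of Theorem~\ref{thm:A}.

Assume now that $f$ has no indifferent cycle. We remove those of $p_0$ by making them attracting, an idea that goes back to Fatou and Shishikura \cite{Shi}.

Choose a large round disk $\Delta\supset\overline N$ and $\gamma>0$ with the following property: every polynomial $g$ with $\sup_\Delta|g-p_0|<\gamma$ restricts to a polynomial-like map $g\colon\Delta_g\to\Delta$ of degree $d'$, where $\Delta_g=\Delta\cap g^{-1}(\Delta)$. This restriction has at most $d'-1$ attracting cycles. Among such polynomials in $\cL\cap\cU$, of any degree, choose $g$ for which the number of these cycles is largest.

\begin{lem}\label{lem:noindiff}
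The map $g\colon\Delta_g\to\Delta$ has no indifferent cycle.
\end{lem}

\begin{proof}
Suppose that $\cO$ is an indifferent cycle of period $n$ and multiplier $\mu$. For a polynomial $r$ and small $s\in\C$, the polynomial $g_s:=\pi(g+sr)$ is again a competitor. Attracting cycles persist, so $g_s$ has no attracting cycle near $\cO$. By the open mapping theorem, the multiplier is constant on each branch of the curve $\{g_s^n(z)=z\}$ through a point of $\{0\}\times\cO$. There are three cases.

\emph{Case 1: $\cO$ meets $h_g(K)$.} Then $\cO=h_g(\cO')$ for a cycle $\cO'$ of $f$. The multiplier of $h_{\pi(\cdot)}(\cO')$ is a holomorphic function on $\cU$. It is constant along each complex line through $g$ in a polynomial direction, so by density it is constant. Hence $\cO'$ is indifferent, contrary to the assumption.

\emph{Case 2: $\cO\subset\overline N\setminus h_g(K)$.} On $\overline N$, the map $g$ coincides with a $\delta_0$-step from $h_g(K)$ to itself. By Lemma~\ref{lem:exp}, the cycle is repelling, a contradiction.

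\emph{Case 3: some $z_0\in\cO$ lies outside $\overline N$.} By Runge's theorem, choose $r$ close to $a+b(z-z_0)$ near $z_0$, and close to $0$ near $\overline N$ and near the other points of $\cO$. The derivative $\partial_sg_s|_{s=0}$ differs from $r$ by a combination of the $r_j$ with coefficients $O(\|r\|_{\cA})$. So its $1$-jet along $\cO$ is as close as we wish to $(a,b)$ at $z_0$ and to $0$ elsewhere.

If $\mu\ne1$, take $(a,b)=(0,1)$. The derivative of the multiplier with respect to $s$ is then close to $\mu/g'(z_0)\ne0$. If $\mu=1$, take $(a,b)=(1,0)$. Then $\partial_sg_s^n(z_0)\neq0$ at $s=0$, so the curve is the graph of a non-constant function $s(z)$. Along it,
\[
(g_s^n)'(z)-1=-s'(z)\,\partial_sg_s^n(z),
\]
which does not vanish identically. In both cases the multiplier is not constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The set $h_g(K)$ lies in the filled Julia set of $g\colon\Delta_g\to\Delta$. By the straightening theorem \cite{DH85}, this map is hybrid equivalent to a polynomial $p$. Attracting and repelling cycles are recognized topologically, so $p$ has no indifferent cycle. The composition of the straightening map with $h_g$ is the required conjugacy.
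\end{proof}

\section{Stable continua of polynomials}\label{sec:puzzle}

We call a continuum $E$ in the Julia set of a map $g$ \emph{$\eps$-stable} if $E$ is not a point and $\diam g^k(E)\le\eps$ for all $k\ge0$.

The polynomial of Theorem~\ref{thm:A} has critical points unrelated to $f$, and these may be infinitely renormalizable. So we cannot apply \cite{KvS} to it directly, and we need the following localized statement. Its proof uses standard puzzle arguments; compare \cite{KvS,RY,DS}.

\begin{prop}\label{prop:poly}
Let $p$ be a polynomial without indifferent cycles, and let $E_i$ be $\eps_i$-stable continua with $\eps_i\to0$. Then there are continua $Y_1\supset Y_2\supset\cdots$ in the Julia set of $p$ and integers $s_n\to\infty$ with $s_n\mid s_{n+1}$, such that for each $n$:
\begin{enumerate}
\item $p^{s_n}(Y_n)\subset Y_n$, and any two of $Y_n,\dots,p^{s_n-1}(Y_n)$ have finite intersection;
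\item infinitely many of the $E_i$ are eventually mapped into $Y_n$.
\end{enumerate}
\end{prop}

We use two known theorems. The first rests on the work of Kozlovski and van Strien \cite{KvS} and of Qiu and Yin \cite{QY}. In this form it is the case of \cite[Theorem C]{DS} in which the domain has finitely many components.

\begin{theorem}\label{thm:box}
Let $\cU\Subset\cV$ be finite unions of Jordan disks with disjoint closures. Let $F\colon\cU\to\cV$ be holomorphic and map each component of $\cU$ properly onto a component of $\cV$. Then every component of the non-escaping set of $F$ is a point or is eventually periodic.
\end{theorem}

The second extends a fixed point theorem of Goldberg and Milnor \cite{GM}. It is the case of \cite[Theorem 7.5.2]{BFMOT} without exit continua.

\begin{theorem}\label{thm:fix}
Let $g$ be a polynomial with connected Julia set, and let $Y$ be a non-degenerate full continuum in its Julia set with $g(Y)\subset Y$. If all fixed points in $Y$ are repelling, then one of them is the landing point of an external ray that is not fixed.
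\end{theorem}

\subsection{Puzzles}
Apply Theorem~\ref{thm:box} to $p$ over a large disk. Each $E_i$ is eventually mapped into a non-degenerate periodic component of the filled Julia set. There are finitely many such components, since each of their cycles contains a critical point. Each is the filled Julia set of a polynomial-like restriction of its first return map. We pass to a subsequence and straighten. It then suffices to prove Proposition~\ref{prop:poly} for a polynomial $g$ with \emph{connected} Julia set $J_g$ and no indifferent cycle.

Following \cite[\S2.1]{KvS}, let $V$ be the domain bounded by an equipotential, with a forward invariant union of closed disks around the attracting periodic points removed. In each bounded periodic Fatou component, take two arcs from the attracting point to distinct repelling periodic points, so that the union of all these arcs is forward invariant. Let $\Gamma_n$ consist of these arcs, the external rays landing at their endpoints, and all external rays landing at points of period at most $n$, together with the landing points.

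Fix $n$, and write $\Gamma=\Gamma_n$. The set $\cR:=\Gamma\cap J_g$ consists of finitely many repelling cycles. The \emph{pieces of depth $k$} are the components of $g^{-k}(V\setminus\Gamma)$. They are simply connected, and two pieces are nested or disjoint. An \emph{end} $\be$ is a nested sequence of pieces $\Pi_k(\be)$, $k\ge0$, one of each depth. The ends form a compact space on which $g$ acts continuously. The \emph{impression} $\bigcap_k\overline{\Pi_k(\be)}$ is a continuum in $J_g$. An end is \emph{critical} if some critical point lies in all its pieces.

\begin{lem}\label{lem:space}
If $\eps$ is small, then every $\eps$-stable continuum $E$ lies in all the pieces of a unique end $\be$. Moreover, the degrees of the maps $g^k\colon\Pi_k(\be)\to\Pi_0(g^k\be)$ tend to infinity.
\end{lem}

\begin{proof}
In a linearizing coordinate at $a\in\cR$, the sets $J_g$ and $\Gamma$ are invariant under multiplication by the multiplier, and they meet only at $a$. So $\dist(z,\Gamma)\ge c|z-a|$ for $z\in J_g$ near $a$, with $c>0$. If $z\in E$ is near $a$, we iterate until $z$ reaches a definite distance from $a$, and find that $\diam E\le C\eps|z-a|$. In particular $a\notin E$. Away from $\cR$, the Julia set is at a definite distance from $\Gamma\cup\partial V$. So for small $\eps$,
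\[
\diam E\le\tfrac12\dist(z,\Gamma\cup\partial V)\qquad(z\in E).
\]
The same holds for each $g^k(E)$. Thus $g^k(E)$ lies in a piece of depth $0$, in which it is surrounded by an annulus of modulus $\frac1{2\pi}\log2$. This defines $\be$.

Suppose that the degrees are bounded along a subsequence. Then $E$ is surrounded in the corresponding pieces $\Pi_k(\be)$ by annuli of definite modulus. As $E$ is not a point, these pieces contain a fixed neighborhood of $E$. All orbits in this neighborhood are bounded, which is impossible for $E\subset J_g$.
\end{proof}

\begin{lem}\label{lem:preper}
The end $\be$ in Lemma~\ref{lem:space} is eventually mapped to a periodic critical end.
\end{lem}

\begin{proof}
If $\be$ is eventually periodic, then its cycle contains a critical end, because the degrees are unbounded. Suppose that $\be$ is not eventually periodic, and let $\cO$ be the closure of its orbit.

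\emph{Case 1: $\cO$ contains no periodic end.} The ends whose impressions meet $\cR$ form a finite forward invariant set, so none of them is in $\cO$. By compactness, there is $m$ with $\Pi_m(\be')\Subset\Pi_0(\be')$ for all $\be'\in\cO$.

In each piece $\Pi_0(\be')$, $\be'\in\cO$, choose a relatively compact Jordan disk that contains the closures of all the pieces $\Pi_m(\be'')$, $\be''\in\cO$, lying in it. We take its boundary to avoid the critical values of $g^m$. Let $\cV$ be the union of these disks, and let $\cU$ be the part of $g^{-m}(\cV)$ in the pieces $\Pi_m(\be'')$. The continuum $E$ does not escape under $g^m\colon\cU\to\cV$. By Theorem~\ref{thm:box}, it is eventually mapped into a periodic component of the non-escaping set. Such a component lies in the pieces of a single end, which is periodic. This is a contradiction.

\emph{Case 2: $\cO$ contains a cycle of ends.} Choose $k_0$ so large that the pieces of depth $k_0$ of this cycle are distinct, and each critical point in one of them lies in all the pieces of the same end. Let $\ell_i<\infty$ be the largest depth at which $g^i\be$ shares a piece with an end of the cycle. Along the cycle, $g$ has the same degree on all pieces of a given end that are deeper than $k_0$. It follows that $\ell_{i+1}=\ell_i-1$ whenever $\ell_i>k_0$.

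Given a large $\ell$, let $t$ be the first time with $\ell_t\ge\ell$, and put $t'=t+\ell_t-k_0$. We pull back $\Pi_{k_0+1}(g^{t'}\be)$ along the orbit. At the times $t\le i\le t'$ we obtain $\Pi_{\ell_i+1}(g^i\be)$, which contains no critical point, by the choice of $k_0$. At the times $i<t$ we obtain subsets of $\Pi_{\ell+t-i}(g^i\be)$. These pieces are pairwise disjoint, by the minimality of $t$, so each critical point occurs in at most one of them.

Hence $g^k\colon\Pi_k(\be)\to\Pi_0(g^k\be)$ has degree bounded independently of $\ell$, where $k=t'+k_0+1$. As $k>\ell$, this contradicts Lemma~\ref{lem:space}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Each puzzle has finitely many critical ends. We apply Lemma~\ref{lem:preper} to $\Gamma_1\subset\Gamma_2\subset\cdots$ in turn and pass to subsequences. This gives periodic ends $\be_n$ for $\Gamma_n$, each refining the previous one, such that the impression $Y_n$ of $\be_n$ eventually receives infinitely many $E_i$. Let $s_n$ be the period of $\be_n$. Then $s_n\mid s_{n+1}$. The impressions of two distinct ends meet only in some finite set $g^{-k}(\cR)$. This gives (1) and (2).

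The continuum $Y_n$ is full. Otherwise it would contain the boundary of a bounded Fatou component, and some impression would contain the boundary of a periodic one. But the two arcs in that component and their external rays cut its boundary into parts that lie on different sides.

Suppose that $s_n=s$ for all large $n$, and take such an $n\ge s$. By Theorem~\ref{thm:fix} applied to $g^s$, the set $Y_n$ contains a fixed point $a$ of $g^s$ whose external rays are permuted non-trivially. These rays belong to $\Gamma_n$, so $Y_n\setminus\{a\}$ lies in one of the sectors that they cut out. Near $a$, the map $g^s$ sends this sector into a different one. This contradicts $g^s(Y_n)\subset Y_n$. Hence $s_n\to\infty$.
\end{proof}

\section{Shrinking of pullbacks and local connectivity}\label{sec:lc}

In this section, we prove Theorem~\ref{thm:B}. Distances are spherical.

If $P$ is finite, then $f$ expands an orbifold metric, and the result is classical \cite[\S19]{Mil}. So we assume that $P$ is infinite. Then either $f$ is non-separating, or $J\subset P$ and $J$ is totally disconnected.

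In neither case is there a Herman ring. This is clear if $J$ is totally disconnected. In the non-separating case, the boundary of a ring lies in $P$, so $X$ lies on one side of an invariant curve of the ring. The other side is an open subset of $L$ that meets $J$, contrary to Montel's theorem. Thus every point of the Fatou set converges to an attracting cycle.

\subsection{Absence of stable continua}

\begin{lem}\label{lem:nostable}
For some $\eps>0$, the map $f$ has no $\eps$-stable continuum.
\end{lem}

\begin{proof}
We may assume that $f$ is non-separating. Let $p$, $h$ and $K=K_W$ be given by Theorem~\ref{thm:A}, where $p$ has no indifferent cycle. Suppose that there are $\eps_i$-stable continua $E_i\subset J$ with $\eps_i\to0$.

Fix $i$, and suppose that $\dist(f^k(E_i),P)\ge2\eps_i$ for infinitely many $k$. For these $k$, a disk of radius $2\eps_i$ centered on $f^k(E_i)$ pulls back univalently to a disk in which $E_i$ is surrounded by an annulus of definite modulus. Then infinitely many iterates map a fixed neighborhood of $E_i$ into disks of radius $2\eps_i$. This is impossible for $E_i\subset J$. So, replacing $E_i$ by an image, we may assume that
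\begin{equation}\label{eq:near}
f^k(E_i)\subset U_{3\eps_i}(P)\qquad\text{for all }k\ge0.
\end{equation}
In particular, $E_i\subset K$ for large $i$.

The continuum $h(E_i)$ lies in the Julia set of $p$. Otherwise uncountably many of its points would converge to an attracting cycle of $p$ in $h(K)$. Then uncountably many points of $J$ would converge to a cycle of $f$. That cycle is repelling, so this is impossible.

Thus Proposition~\ref{prop:poly} applies to the continua $h(E_i)$. It gives $Y_n$ and $s_n$. Put
\[
Z_n':=P\cap J\cap h^{-1}(Y_n),\qquad Z_n:=\bigcap_{k\ge0}f^{ks_n}(Z'_n).
\]
The $Z_n$ are nested, $f^{s_n}(Z_n)=Z_n$, and their first $s_n$ images have pairwise finite intersections. By \eqref{eq:near}, the set $Z'_n$ is non-empty, and any neighborhood of it contains the $f^{s_n}$-orbit of an image of $E_i$, for infinitely many $i$. The same therefore holds for any neighborhood of $Z_n$.

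If $f^{s_n}$ were uniformly expanding on $Z_n$, then it would expand small continua in a neighborhood of $Z_n$, contrary to the stability of the $E_i$. So it is not. In particular $Z_n$ is infinite, as all cycles in $J$ are repelling. Hence $f$ is solenoidal, a contradiction.
\end{proof}

The passage to shrinking is a compactness argument familiar from continuum-wise expansive dynamics \cite{Kat}.

\begin{lem}\label{lem:shrink}
Pullbacks of $f$ shrink.
\end{lem}

\begin{proof}
Take $\eps$ as in Lemma~\ref{lem:nostable}, and smaller than the distance from $J$ to the attracting cycles. If a continuum meets $J$ and all its images have diameter at most $\eps$, then it lies in $J$, so it is a point. By compactness, for each $\eta>0$ there is $n(\eta)$ with the following property: if a continuum $E$ meets $J$ and $\diam f^k(E)\le\eps$ for $0\le k\le n(\eta)$, then $\diam E<\eta$.

Choose $r$ so that the pullbacks of disks $B(z,r)$, $z\in J$, by at most $n(\eps/2)$ iterates have diameter at most $\eps$. Suppose that some pullback $U$ by $f^n$ has diameter greater than $\eps$, with $n$ minimal. Then $\overline U$ contains a continuum that meets $J$ and has diameter between $\eps/2$ and $\eps$. Its first $n>n(\eps/2)$ images have diameter at most $\eps$, a contradiction. So all pullbacks have diameter at most $\eps$, and those by at least $n(\eta)$ iterates have diameter less than $\eta$.
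\end{proof}

\subsection{Local connectivity}

\begin{proof}[Proof of Theorem \ref{thm:B}]
It remains to treat a connected Julia set $J\ne\wC$. Let $\eta_n\to0$ bound the diameters of the pullbacks of the disks $B(z,r)$, $z\in J$, by $n$ or more iterates. By Whyburn's criterion \cite{Why}, it suffices to show that the Fatou components have locally connected boundaries and that their diameters tend to $0$.

Let $U$ be a periodic Fatou component, with first return map $F$ of degree $d_U$. It is a simply connected attracting basin. Choose a collar $\mathcal C\subset U\setminus P$ of $\partial U$ with $U\cap F^{-1}(\mathcal C)\subset\mathcal C$. As in the hyperbolic case \cite[\S19]{Mil}, lifting gives a continuous map $\gamma\colon\T\times[0,\infty)\to\mathcal C$ such that
\[
F(\gamma(\theta,t+1))=\gamma(d_U\theta,t).
\]
The loops $\gamma(\cdot,t)$ go once around $\mathcal C$ and tend to $\partial U$. For fixed $m$, the arcs $\gamma(\theta,[t,t+m])$ have bounded hyperbolic length in $\mathcal C$, so their diameters tend to $0$ as $t\to\infty$.

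Choose $m$ with $\eta_m<r/4$. Then choose $t_0$ so that the arcs $\gamma(\theta,[t_0,t_0+m])$ have diameter less than $r/4$ and start within $r/4$ of $J$. We claim that every arc $\gamma(\theta,[t_0,t_0+km])$ has diameter less than $r/2$. Such an arc consists of $\gamma(\theta,[t_0,t_0+m])$, followed by a lift under $F^m$ of an arc of the same kind with $k-1$ in place of $k$. By induction, the latter arc lies in a disk $B(z,r)$ with $z\in J$. So its lift has diameter at most $\eta_m$, and the claim follows.

Consequently the tails $\gamma(\theta,[t_0+n,\infty))$ have diameter at most $\eta_n$. The loops converge uniformly, so $\partial U$ is a continuous image of the circle. The boundaries of the other Fatou components are then locally connected as well.

Finally, cut $\T\times[t_0,\infty)$ into $M$ strips, each mapped by $\gamma$ into a disk $B(z,r)$ with $z\in J$. Suppose that a component $U'$ first reaches a periodic component at time $n$, and that this component is $U$. Each critical point is met at most once on the way, so $f^n\colon U'\to U$ has degree at most a fixed $d_0$. The lifts of the strips to $U'$ form a connected union of at most $d_0M$ sets of diameter at most $\eta_n$, and its closure contains $\partial U'$. Since $U'$ is disjoint from $U$, it follows that $\diam U'\to0$ as $n\to\infty$. There are finitely many components for each $n$, so the proof is complete.
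\end{proof}

\section{Bi-neutral quadratics}\label{sec:bineutral}

\begin{proof}[Proof of Theorem \ref{thm:D}]
The holomorphic index formula gives $\rho_1\rho_2\ne1$, so $f$ lies on the regular boundary of $\mathcal H_{z^2}$. By \cite[Theorem D]{DLuo}, some Jordan curve $\gamma\subset\wC\setminus P$ separates $P_1$ from $P_2$. Let $X$ be the component of $\wC\setminus P$ that contains $\gamma$.

\emph{The map is non-separating.} The set $P$ is infinite, as $f$ has an irrationally indifferent point. Since $\gamma$ separates the two critical values, $f^{-1}(X)$ is connected, and $f^{-1}(\gamma)$ is a Jordan curve that separates $P_1$ from $P_2$. The curves $\gamma$ and $f^{-1}(\gamma)$ either intersect or bound an annulus disjoint from $P$. Hence $f^{-1}(X)\subset X$. If $X$ missed $J$, it would lie in a completely invariant Fatou component. This would give a third non-repelling cycle, contrary to the Fatou--Shishikura inequality \cite{Shi}.

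The curve $\gamma$ splits the hull into two forward invariant parts $L_j\supset P_j$. Both $\alpha_1$ and $\alpha_2$ lie in $L$, because $P$ contains all Cremer points and the boundaries of all Siegel disks. Take a standard neighborhood $N=N_1\sqcup N_2$ that avoids $\gamma$, with $L_j\subset N_j$. We apply Theorem~\ref{thm:stab}.

\emph{Variation of the multipliers.} Every neighborhood of $\alpha_j$ contains a non-degenerate forward invariant continuum through $\alpha_j$ \cite{PM}. Small such continua lie in $K$. So $h_w(\alpha_j)$ is never a repelling fixed point of $R_w\circ(\id+w)$. By the maximum principle, its multiplier is $\rho_j$ for all $w$.

Now let $w\in\cA$ vanish at $\alpha_1$ and $\alpha_2$. The derivative of $R_{tw}\circ(\id+tw)$ at $t=0$ is $\dot R+f'w$, and the term $f'w$ changes the multiplier at $\alpha_j$ at the rate $\rho_jw'(\alpha_j)$. Hence the fixed point of $R_{tw}$ near $\alpha_j$ has multiplier
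\begin{equation}\label{eq:mult}
\rho_j\big(1-t\,w'(\alpha_j)+O(t^2)\big).
\end{equation}

Suppose that both fixed points lie in the same part, say $L_1$. Choose $w=0$ on $N_2$, with $w'(\alpha_1)=w'(\alpha_2)=1$. For small $t>0$, the map $R_{tw}$ has two attracting fixed points in $N_1$. But one of its two critical values has its orbit in $h_{tw}(P_2)\subset N_2$. This is impossible. So we can label the parts so that $\alpha_j\in L_j$.

\emph{Straightening.} Take $w=0$ on $N_1$ and $w=z-\alpha_2$ on $N_2$, and fix a small $t>0$. Then $h_{tw}$ is a hybrid conjugacy on $L_1$ from $f$ to the quadratic rational map $R_{tw}$. By \eqref{eq:mult}, this map has an attracting fixed point in $N_2$. Its basin misses $h_{tw}(L_1)$, so it contains exactly one critical point.

Removing a suitable closed disk from this basin leaves a quadratic-like restriction of $R_{tw}$ whose filled Julia set contains $h_{tw}(L_1)$. It has a fixed point of multiplier $\rho_1$, so it is hybrid equivalent to $z\mapsto\rho_1z+z^2$ \cite{DH85}. The composition of the two conjugacies proves the theorem for $j=1$. The case $j=2$ is symmetric.
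\end{proof}

\end{document}
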